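\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\res}[2]{\left(\frac{#1}{#2}\right)}

\title{Reciprocity is the Only Obstruction to Powers in Generalized Circle Packings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

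\begin{abstract}
The Local-Global Conjecture fails for Apollonian packings and many of their generalizations, because reciprocity laws exclude whole families of curvatures $um^k$. We prove a converse. We attach one power residue symbol to each circle, and show that congruences and this symbol are the only reasons for such a family to be missing. When $k$ is even, almost every member of the family which they allow is a curvature. The result holds over every imaginary quadratic field, for integral packings whose circles have tangencies and congruence stabilizers. These include the Apollonian, octahedral, cubic, square, and triangular packings.
\end{abstract}

\maketitle

\section{Introduction}

For twenty years, it was expected that an integral Apollonian packing contains every large curvature allowed by congruences \cite{GLMWY, FS}. Haag, Kertzer, Rickards and Stange refuted this Local-Global Conjecture by showing that quadratic and quartic reciprocity can exclude families $um^2$ and $um^4$ \cite{HKRS}. Shi, Shi, Whitehead, Williams-Tracy and Zhang then found quadratic obstructions in the octahedral, cubic, square, and triangular packings \cite{SSWWZ}, and Rickards and Stange found them in Eisenstein packings \cite{RS}.

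These theorems say that certain families are absent. The evidence that the remaining families are present has been computational. The authors of \cite{SSWWZ} note that they cannot rule out further quadratic obstructions, leave open the existence of obstructions of higher order, and suggest that a general framework should exist. The density one theorems of Bourgain and Kontorovich \cite{BK} and of Fuchs, Stange and Zhang \cite{FSZ} do not help here, since their exceptional sets are large enough to contain any such family.

In this article we give a general framework and prove that it accounts for every missing family $um^k$. Let $K$ be an imaginary quadratic field with ring of integers $\OO$. Let $\mu$ be its group of roots of unity, and let $e=|\mu|\in\{2,4,6\}$. A \emph{packing} is a set of oriented circles with disjoint interiors. It is \emph{integral} if a unit of length has been chosen which makes all curvatures integers.

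\begin{definition}\label{CongDef}
An integral packing $\A$ is a \emph{congruence packing} over $K$ if, in a suitable affine coordinate,
\begin{enumerate}
\item $\A$ is a finite union of orbits of a group $\Gamma\le \SL(2,\OO)$;
\item every circle of $\A$ is tangent to another circle of $\A$;
\item for every $\C\in\A$ there is $g\in\GL(2,K)$ such that $g\C=\hat\R$ and $g\Gamma g^{-1}$ contains a congruence subgroup of $\SL(2,\Z)$.
\end{enumerate}
\end{definition}

These are essentially the hypotheses of \cite{FSZ}. They hold for integral Apollonian packings, for the $K$-Apollonian packings of \cite{Stange}, and for the four types in \cite{SSWWZ}.

In Section \ref{Background} we choose a finite set $S$ of bad primes for $\A$, and attach a symbol $\psi(\C)\in\mu$ to each circle of nonzero curvature. For $r\mid e$ we put $\psi_r=\psi^{e/r}$. Up to a congruence factor, $\psi_2$ is the Kronecker symbol between tangent curvatures used in \cite{HKRS, SSWWZ}. By construction, $\psi_r(\C)=1$ whenever the part of the curvature prime to $S$ is an $r$th power. This suggests the following refinement of the usual notion of an \emph{admissible} integer, one which is congruent to a curvature modulo every integer.

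\begin{definition}\label{Unobstructed}
For a positive integer $n$, let $r(n)$ be the greatest common divisor of $e$ and the exponents $v_p(n)$ for $p\notin S$. We call $n$ \emph{unobstructed} if, for every modulus $M$ composed of primes in $S$, some circle $\C\in\A$ has nonzero curvature congruent to $n$ mod $M$ and $\psi_{r(n)}(\C)=1$.
\end{definition}

Every positive curvature is unobstructed, and so is every admissible $n$ with $r(n)=1$. Thus the admissible integers which are obstructed lie in finitely many families $um^2$ and, when $K=\Q(\sqrt{-3})$, finitely many families $um^3$. Our main result is the following.

\begin{theorem}\label{Main}
Let $\A$ be a congruence packing, and let $u$ and $k$ be positive integers.
\begin{enumerate}
\item The family $\{um^k: m\ge1\}$ contains a curvature of $\A$ if and only if it contains an unobstructed integer. In that case it contains infinitely many curvatures.
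\item If $k$ is even, the set of $m$ for which $um^k$ is unobstructed but is not a curvature has density zero.
\end{enumerate}
\end{theorem}

So quadratic reciprocity tells the whole story for these families, except over $\Q(i)$ and $\Q(\sqrt{-3})$, where one quartic or cubic symbol must be added. The proof treats each $\Gamma$-orbit separately, so it also covers the partial obstructions on color classes of circles found in \cite{SSWWZ}. Here is a concrete consequence. When the invariant $\chi_2(\A)$ of \cite{HKRS, SSWWZ} equals $-1$, no square is a curvature. We obtain the other half of the dichotomy.

\begin{corollary}\label{Squares}
Let $\A$ be a primitive integral Apollonian, octahedral, cubic, square, or triangular packing for which $\chi_2(\A)$ is defined and equal to $1$. Then $m^2$ is a curvature for almost all $m$ for which it is admissible. In the octahedral and cubic cases the same is true of $m^k$, for every even $k$.
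\end{corollary}

The proof has three steps. In Section \ref{Invariant} we prove a single formula for the change in $\psi$ across a tangency. It needs no coprimality hypothesis, and takes the place of the case analysis and coprime paths of \cite{HKRS, SSWWZ}. It is related to Kubota's character \cite{Kubota}, although we do not use that character. In Section \ref{SquareClasses} we find one curvature in each unobstructed square class, by setting Sarnak's shifted binary form \cite{Sarnak} equal to $um^2$. Around a circle of prime curvature, the resulting quadric has one nontrivial local condition, and reciprocity identifies it with $\psi_2=1$.

The main step, in Section \ref{Powers}, passes from one curvature to almost all. We let the stabilizer of a circle of curvature $ub^2$ act on a circle two tangencies away. Producing the curvature $ut^2$ then becomes a norm equation in a biquadratic field, which has a rational solution linear in $t$. To make the solution integral we conjugate one of its prime factors, in the spirit of Bernays' work on binary forms \cite{Bernays}. Almost every $t$ supplies a suitable factor. When $t$ is itself a power, a Kummer extension can interfere, and we show that this interference is exactly the quartic or cubic symbol.

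The revised conjecture of \cite{HKRS} suggests that \emph{every} sufficiently large unobstructed integer is a curvature. We do not prove this. We also leave open the density statement for odd $k\geq 3$, and the case of packings with noncongruence stabilizers.

\section{Background and Notation}\label{Background}

Write $K=\Q(\delta)$, where $\delta=i\sqrt d$ and $d$ is squarefree, and write $\N$ for the norm from $K$ to $\Q$. Let $H(L)$ be the principal congruence subgroup of level $L$ in $\SL(2,\Z)$. For column vectors $x=(\alpha,\beta)$ and $x'=(\alpha',\beta')$, define the Hermitian form
\[
D(x,x')=(\alpha\bar\beta'-\beta\bar\alpha')/\delta,\qquad D(x)=D(x,x).
\]
Expanding $\alpha$ and $\beta$ in the basis $1,\delta$ turns $x$ into a rational $2\times2$ matrix of determinant $-D(x)/2$. Therefore, over $\Q$, over $\Q_p$, or over $\Z_p$ with $p\nmid 2d$,
\begin{equation}\label{Transitive}
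\text{if $D(x)=D(y)$ is invertible, then $y=hx$ for a unique $h\in\SL(2)$.}
\end{equation}
The matrix $h$ depends continuously on $x$ and $y$.

Fix a $\Gamma$-orbit in $\A$, a circle $\C_0$ in it, and a circle $\C_1\in\A$ tangent to $\C_0$. Their point of tangency is $K$-rational. So we can choose $g\in\GL(2,K)$ mapping the interior of $\C_0$ to the lower half-plane and the point of tangency to $\infty$. Then $g\C_1=\tau\hat\R$, where
\[
\tau=\begin{pmatrix}1&\sigma\\0&1\end{pmatrix},\qquad \sigma=\frac{s\delta}{2},\qquad s\in\Q_{>0}.
\]
By Definition \ref{CongDef}, $g\Gamma g^{-1}$ contains $H(L)$ and $\tau H(L)\tau^{-1}$ for some $L$. Put $e_1=(1,0)$ and $\X=g\Gamma e_1$. For $\gamma\in\Gamma$, the circle $\gamma^{-1}\C_0$ corresponds to the vector $x=g\gamma e_1\in\X$. Its curvature is $cD(x)$, for a constant $c\in\Q_{>0}$. The tangent circle $\gamma^{-1}\C_1$ has curvature $cD_1(x)$, where
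\begin{equation}\label{Tangent}
D_1(x)=-D(\tau^{-1}x)=s\N\beta-D(x).
\end{equation}

Any integral M\"obius image of a congruence packing is again a congruence packing. Indeed, its curvatures are the values of the same Hermitian forms at another vector $v$. Rationality of these values forces $v$ to be proportional to a vector in $K^2$, and we may conjugate $\Gamma$ within $\SL(2,K)$ and intersect with $\SL(2,\OO)$. Thus it is enough to check Definition \ref{CongDef} for one packing of each type; the required groups are given in \cite{FSZ, SSWWZ}.

Let $S$ be a finite set of primes, containing those dividing $6dL$, such that $s$ and $c$ are $S$-units and $g\in\GL(2,\OO[1/S])$. We take one $S$ for all orbits. For a finite set of primes $P$ we write $\Z_P=\prod_{p\in P}\Z_p$, $\Q_P=\prod_{p\in P}\Q_p$ and $K_P=K\otimes\Q_P$, and we write $\OO_p=\OO\otimes\Z_p$. A vector in $K^2$ is \emph{unimodular} if its coordinates generate $\OO[1/S]$. The vectors of $\X$ are unimodular, and $\X$ has compact closure in $K_S^2$.

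For $p\notin S$ and $z\in\OO_p^\times$, let $\res zp\in\mu$ be the product of the $e$th power residue symbols of $z$ at the primes above $p$. This character maps $(\OO/p)^\times$ onto $\mu$. It is trivial on $\F_p^\times$, because complex conjugation inverts $\mu$. Its $(e/2)$th power is the Legendre symbol of $\N z$.

Let $x$ be unimodular with $D(x)\ne0$. If $p\notin S$ divides $D(x)$, the matrix of $x$ has rank one mod $p$. So $x\equiv z_p\xi \bmod p$, with $\xi\in\F_p^2$ and $z_p\in(\OO/p)^\times$ unique up to $\F_p^\times$. We define
\begin{equation}\label{Psi}
\psi(x)=\prod_{p\notin S,\ p\mid D(x)}\res{z_p}{p}^{v_p(D(x))},\qquad \psi_r(x)=\psi(x)^{e/r}.
\end{equation}
This is invariant under $\SL(2,\Z[1/S])$. For $x\in\X$ it therefore depends only on the corresponding circle, and it is the symbol $\psi(\C)$ of the introduction. We write $\X_r$ for the closure in $K_S^2$ of $\{x\in\X: D(x)\neq0,\ \psi_r(x)=1\}$. By compactness, $n$ is unobstructed if and only if $n\in cD(\X_{r(n)})$ for one of the orbits.

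Apart from class field theory and the classical theory of quadratic forms, we use two results.

\begin{theorem}[{\cite[Corollary 1.4 and Theorem 1.6]{FSZ}}]\label{DensityOne}
Let $\Lambda\le\SL(2,K)$ be a geometrically finite, Zariski dense Kleinian group of infinite covolume, with entries in a fractional ideal, containing some $H(Q)$. Let $M,M'\in\SL(2,K)$, with $M'\hat\R$ tangent to $\hat\R$, and scale the curvatures of the circles $M\Lambda M'\hat\R$ to be integers. Then the admissible integers form a union of classes to some modulus $L_0$. All but $O(X^{1-\eta})$ of those in $[0,X]$ are curvatures, for some $\eta>0$.
\end{theorem}

\begin{theorem}[{\cite{CH}}]\label{Purity}
Let $G$ be the spin group of a nondegenerate indefinite rational quadratic form in at least three variables. The complement in $G$ of any closed subvariety of codimension at least two satisfies strong approximation away from the real place.
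\end{theorem}

\section{The Reciprocity Invariant}\label{Invariant}

Let $(z,t)_p$ be the product of the Hilbert symbols of order $e$ at the primes of $K$ above $p$. We normalize it so that $(z,t)_p=\res zp^{v_p(t)}$ for $p\notin S$, $z\in\OO_p^\times$ and $t\in\Q_p^\times$. For $p\notin S$ the symbol is trivial if either argument is $1$ mod $p$. It is also trivial if both arguments lie in $\Q_p^\times$, since $\res{\cdot}{p}$ is trivial on $\F_p^\times$ and $(p,-p)_p=1$.

\begin{proposition}\label{Edge}
Let $x=(\alpha,\beta)$ be unimodular, and suppose that $n=D(x)$ and $n'=D_1(x)$ are nonzero. Then
\[
\psi(\tau^{-1}x)=\psi(x)\prod_{p\in S}(\beta,-n/n')_p .
\]
\end{proposition}

\begin{proof}
By Hilbert reciprocity, it suffices to show that each $p\notin S$ contributes $(\beta,-n/n')_p$ to $\psi(x)/\psi(\tau^{-1}x)$. Recall that $n+n'=s\N\beta$. If $p$ divides both $n$ and $\N\beta$, then $x\equiv z_p\xi$ forces $p\mid\beta$. In that case $\alpha$ is a unit at $p$, and we may take $z_p=\alpha$ for both $x$ and $\tau^{-1}x$.

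If $p\nmid\N\beta$, we may take $z_p=\beta$ wherever it is needed. The contribution is $\res\beta p^{v_p(n/n')}$, as required.

If $v_p(n)<v_p(\N\beta)$, then $-n/n'\equiv1\bmod p$. The symbol and the contribution are both trivial.

Finally suppose that $0<v_p(\N\beta)\le v_p(n)$. Write $\beta=p^i\beta_0$, with $i\ge1$ and $\beta_0\in\OO_p\setminus p\OO_p$. Since $n=p^iD((\alpha,\beta_0))$ has valuation at least $2i$, we have $\beta_0\in\F_p^\times\alpha$ mod $p$. So $\beta/\alpha$ is a rational number times an element congruent to $1$. Hence $(\beta,-n/n')_p=\res\alpha p^{v_p(n/n')}$, which is the contribution.
\end{proof}

For a multiple $Q$ of $L$ composed of primes in $S$, put
\[
\Lambda_Q=\langle H(Q),\ \tau H(Q)\tau^{-1}\rangle .
\]
This group preserves $\X$. Call $x_0=(\alpha,\beta)\in K_S^2$ \emph{generic} if $D(x_0)$, $D_1(x_0)$ and $\N\beta$ lie in $\Q_S^\times$. The set $\X_r$ is preserved by the closure of $H(L)$, which is open in $\SL(2,\Q_S)$. By \eqref{Transitive}, a point of $\X_r$ with $D\in\Q_S^\times$ can therefore be made generic by an arbitrarily small move in $\X_r$ which does not change $D$.

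\begin{lemma}\label{Stable}
A generic point $x_0$ has arbitrarily small compact open neighborhoods $U$ with the following properties. On $U$, the classes of $D$ and $D_1$ in $\Q_S^\times/\Z_S^{\times2}$ are constant. For all sufficiently divisible $Q$, the group $\Lambda_Q$ preserves $U$, and $\psi(\lambda x)=\psi(x)$ for all $\lambda\in\Lambda_Q$ and all unimodular $x\in U$.
\end{lemma}

\begin{proof}
Take for $U$ a small ball around $x_0$ on which these classes and the product in Proposition \ref{Edge} are constant. Matrices close to the identity preserve $U$. Now $\psi(x)$ is invariant under $H(Q)$, and $\psi(\tau^{-1}x)$ is invariant under $\tau H(Q)\tau^{-1}$. Their ratio is constant on $U$, so each is invariant under both groups.
\end{proof}

We call such a pair $(U,Q)$ a \emph{stable pair} at $x_0$.

\begin{lemma}\label{Strong}
The group $\Lambda_Q$ is dense in $\prod_{p\notin S}\SL(2,\OO_p)$.
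\end{lemma}

\begin{proof}
For each $p\notin S$, the closure contains the factor $\SL(2,\Z_p)$ and its conjugate by $\tau$. So it contains the commutator of $\tau$ with $\mathrm{diag}(2,1/2)$ in that factor, which is translation by $-3\sigma$. Since $\OO_p=\Z_p+3\sigma\Z_p$, it contains all elementary matrices over $\OO_p$, and these generate $\SL(2,\OO_p)$.
\end{proof}

\section{Square Classes}\label{SquareClasses}

In this section and the next, $r$ is an even divisor of $e$ and $u$ is a positive rational $S$-unit. Our first goal is to produce a single vector with $D$ in the square class of $u$.

\begin{proposition}\label{Existence}
Let $x_0\in\X_r$ with $D(x_0)\in u\Q_S^{\times2}$, and let $\Sigma$ be a finite set of primes outside $S$. Every neighborhood of $x_0$ contains a vector $x\in\X$ with $\psi_r(x)=1$ and $D(x)=ub^2$, where $b\in\Z[1/S]$ is prime to $\Sigma$.
\end{proposition}

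We may assume that $x_0$ is generic. Fix a stable pair $(U,Q)$, with $U$ inside the given neighborhood and $Q$ large. We need two lemmas.

\begin{lemma}\label{PrimeCircle}
There is $x=(\alpha,\beta)\in\X\cap U$ with $\psi_r(x)=1$ and $D_1(x)=a_0\ell$, where $a_0$ is a positive $S$-unit, $\ell\notin S\cup\Sigma$ is prime, and $\beta\in\OO_\ell^\times$.
\end{lemma}

\begin{proof}
Take $x_1\in\X\cap U$ with $\psi_r(x_1)=1$. Its $\Lambda_Q$-orbit lies in $\X\cap U$, and $\psi_r=1$ on this orbit. For a fixed positive $S$-unit $a_0$, the numbers $D_1(\lambda x_1)/a_0$ are integers prime to $S$. They are the scaled curvatures of $M\Lambda_Q\tau\hat\R$, where $Mx_1=e_1$.

Theorem \ref{DensityOne} applies to $\Lambda_Q$. It is Zariski dense because it contains lattices in the stabilizers of two different circles. The isometric spheres of its two generating subgroups have radius at most $1/Q$ and are centered on two parallel lines. For large $Q$ their Ford domains therefore intersect in a finite-sided fundamental domain of infinite volume.

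By Lemma \ref{Strong}, some $\lambda x_1$ is congruent to $(0,1)$ modulo the primes outside $S$ dividing $L_0$. Since $D_1((0,1))=s$, there is an admissible class prime to $L_0$. This class contains $\gg X/\log X$ primes up to $X$, so infinitely many primes $\ell$ occur. For the corresponding vector, $\tau^{-1}x\equiv z\xi\bmod\ell$. Acting by $\tau H(Q)\tau^{-1}$, which preserves $D_1$, we can make the second coordinate of $\xi$ nonzero. Then $\beta\in\OO_\ell^\times$.
\end{proof}

Fix this $x$, and put $a=a_0\ell$ and $n=D(x)$. By \eqref{Tangent}, $\ell\nmid n$.

\begin{lemma}\label{Sign}
The number $un$ is a square in $\Q_\ell$.
\end{lemma}

\begin{proof}
If $p\notin S$ divides $n$, then $s\N\beta\equiv a\not\equiv0\bmod p$. So the factor of $\psi_2(x)$ at $p$ is the quadratic Hilbert symbol of $sa$ and $un$ over $\Q_p$. This Hilbert symbol is trivial at the real place because $sa>0$, and at $S$ because $un$ is a square there. Its only other possibly nontrivial value is at $\ell$, where it is the Legendre symbol of $un$. By the product formula, this Legendre symbol equals $\psi_2(x)=1$.
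\end{proof}

\begin{proof}[Proof of Proposition \ref{Existence}]
Write $\tau^{-1}x=(\alpha',\beta)$ and $f(X,Y)=s\N(X\alpha'+Y\beta)$. If $h\in H(Q)$ has bottom row $(X,Y)$, then $D(\tau h\tau^{-1}x)=f(X,Y)-a$ by \eqref{Tangent}. Every coprime pair congruent to $(0,1)$ mod $Q$ is such a bottom row. So it suffices to solve
\begin{equation}\label{Ternary}
f(X,Y)-uZ^2=a
\end{equation}
with $(X,Y)$ such a pair, and with $Z\in\Q$ a unit at $\Sigma$.

These conditions can be met by a point $R_p$ over each $\Q_p$. For $p\in S\cup\{\ell\}$ take $R_p=(0,1,\sqrt{n/u})$, using Lemma \ref{Sign} at $\ell$. At any other $p$, the elements $\alpha',\beta$ form a basis of $\OO_p$, so $f$ represents every unit. One of $a+u$ and $a+4u$ is a unit, and we take $Z=1$ or $Z=2$. The form $f-uZ^2$ is indefinite, so by Hasse--Minkowski \eqref{Ternary} has a rational point $R$. For all but finitely many $p$ we may take $R_p=R$.

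Next we remove the spinor obstruction; compare \cite{CTX}. By Witt's theorem, $R_p=g_pR$ for rotations $g_p$ of $f-uZ^2$, almost all trivial. The spinor norms of rotations fixing $R$ are the local norms from the real quadratic field $\Q(\sqrt{dua})$, which is ramified at $\ell$. The binary lattice $\{X=0\}$ over $\Z_\ell$ is unimodular, so it splits off and has rotations with every unit spinor norm. We may apply such a rotation to $R_\ell$, because $\ell^2\nmid a$ makes $(X,Y)$ primitive at every $\Z_\ell$-point of \eqref{Ternary}. In this way we arrange that the idele of spinor norms of the $g_p$ is killed by the quadratic character of $\Q(\sqrt{dua})$. It is then a rational number times a norm. Every nonzero rational number is the spinor norm of a rational rotation of an indefinite ternary form \cite[101:8]{OMeara}. After moving $R$ by such a rotation, every $R_p$ lies in the orbit $G(\Q_p)R$ of the spin group $G$. Again we may take $R_p=R$ for almost all $p$.

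The set of $g\in G$ for which $gR$ has $X=Y=0$ is a curve, so it has codimension two. By Theorem \ref{Purity}, some point of $G(\Q)R$ is close to $R_p$ at a large finite set of primes, and has $(X,Y)$ integral and primitive at all other primes. This point solves \eqref{Ternary} as required.
\end{proof}

\section{Families of Powers}\label{Powers}

This section proves the following local form of Theorem \ref{Main}.

\begin{proposition}\label{Local}
Let $k=2j$ and $r=\gcd(k,e)$. Suppose that $m_0\in\Z_S\cap\Q_S^\times$ and $um_0^k\in D(\X_r)$. Then $um^k\in D(\X)$ for almost all positive integers $m$ in some neighborhood of $m_0$ in $\Z_S$.
\end{proposition}

For now, let $r$ be any even divisor of $e$. Fix a generic $x_0\in\X_r$ with $D(x_0)=ut_0^2$ for some $t_0\in\Q_S^\times$, and a stable pair $(U,Q)$ at $x_0$. We take $Q$ so divisible that
\[
\Delta=1+\sigma^2Q^2
\]
is a negative integer, congruent to $1$ modulo $8$ and modulo every prime in $S$. Let $H_p$ be the closure of $H(Q)$ in $\SL(2,\Z_p)$. Define
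\[
\gamma=\tau\begin{pmatrix}1&0\\Q&1\end{pmatrix}\tau^{-1}
=\begin{pmatrix}1+\sigma Q&-\sigma^2Q\\Q&1-\sigma Q\end{pmatrix}\in\Lambda_Q,
\qquad J=\begin{pmatrix}1&0\\0&-1\end{pmatrix}\gamma .
\]
Direct computation gives $(J-\sigma Q)^2=\Delta$, $\det J=-1$, and
\begin{equation}\label{JForm}
D(Jy,y')=-D(y,Jy'),\qquad D(\gamma y)=-D(Jy)=D(J^2y,y).
\end{equation}
For a rational vector $\xi$ we have
\begin{equation}\label{Binary}
D(\gamma\xi)=s\left((Q\xi_1+\xi_2)^2-\Delta\xi_2^2\right).
\end{equation}

Since $|\Delta|\equiv7\bmod 8$, some prime outside $S$ divides $\Delta$ to an odd power. So $E=K[J]\cong K(\sqrt\Delta)$ is a biquadratic field, ramified over $K$ at a prime not dividing $6$. Its roots of unity have order dividing $24$, and so they all lie in $\mu$. The element $J$ is a unit of $E$. The adjoint for $D$ acts on $E$ as complex conjugation, with $\bar J=-J$ and with real quadratic fixed field $F=\Q(J^2)$. We regard $K^2$ as a one-dimensional vector space over $E$.

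\begin{lemma}\label{Identity}
There is $y_1\in K^2$ with $D(y_1)=0$ and $D(\gamma y_1)=u$. For any such vector, over $\Q$ or over $\Q_p$,
\[
w\bar w=t_1-t_2J^{-2}\quad\Longleftrightarrow\quad D(wy_1)=ut_2\ \text{ and }\ D(\gamma wy_1)=ut_1 .
\]
\end{lemma}

\begin{proof}
The extension $E/F$ is split above $S$, where $\Delta$ is a square. It is unramified at all other finite places, since $E=F(\delta)$. By Hasse's norm theorem, the positive $S$-unit $u/(sQ^2)$ equals $w_1\bar w_1$ for some $w_1\in E$. Since $D(e_1)=0$ and $D(\gamma e_1)=sQ^2$, we can take $y_1=w_1e_1$.

We have $D(J^2y_1,y_1)=u$. As $J^2+J^{-2}$ is rational, also $D(J^{-2}y_1,y_1)=-u$. The equivalence now follows from $D(wy_1)=D(w\bar wy_1,y_1)$ and \eqref{JForm}, because $1,J^{-2}$ is a basis of $F$.
\end{proof}

Given $b\in\Q^\times$, call $y$ a \emph{solution for $t$} if
\[
D(y)=ub^2,\qquad D(\gamma y)=ut^2 .
\]
Put $\theta=bJ^{-1}$, so that $\bar\theta=-\theta$. By Lemma \ref{Identity}, the vectors
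\begin{equation}\label{Line}
y=\zeta\,(t-\theta)\,y_1,\qquad \zeta\bar\zeta=1,
\end{equation}
are solutions for $t$. They are all the solutions when $t-\theta$ is invertible. If $x\in\X$ has $D(x)=ub^2$ and some solution $y$ lies in $H(Q)x$, then $\gamma y\in\X$ and so $ut^2\in D(\X)$. We first find such solutions locally.

\begin{lemma}\label{LocalSolutions}
There are a point $y_0\in\X_r\cap U$, a neighborhood $U_0\subset U$ of $y_0$, and a neighborhood $V\subset\Q_S$ of $t_0$, with the following property. Let $x\in\X\cap U_0$ have $D(x)=ub^2$, with $b\in\Z[1/S]$ prime to $\Delta$. Then
\begin{enumerate}
\item for $t\in V$, there is a solution for $t$ in $\left(\prod_{p\in S}H_p\right)x$;
\item for $p\notin S$ and $t\in\Z_p$, there is a solution for $t$ in $H_px$, unless $p$ divides both $b$ and $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
The points $\gamma^{-1}hx_0$ with $h\in\prod_{p\in S}H_p$ lie in $\X_r\cap U$. By \eqref{Transitive} they form an open subset of the quadric $D(\gamma y)=ut_0^2$. So one of them is $y_0=w_0y_1$ with $w_0$ invertible in $E_S$. The norm $E_S^\times\to F_S^\times$ is an open map, so $y\mapsto(D(y),D(\gamma y))$ is open near $y_0$ by Lemma \ref{Identity}. Thus, for $x$ near $y_0$ and $t$ near $t_0$, there is a solution near $y_0$. By \eqref{Transitive} it differs from $x$ by a matrix near the identity. This proves (1).

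Let $p\notin S$ with $p\nmid b$. Choose $z\in\OO_p^\times$ of norm $u/(sQ^2)$. Lemma \ref{Identity}, with $ze_1$ in place of $y_1$, shows that $(t-\theta)ze_1\in\OO_p^2$ is a solution. It lies in $H_px$ by \eqref{Transitive}.

If $p\mid b$, then $x\equiv z\xi$ and $D(\gamma hx)\equiv\N z\cdot D(\gamma h\xi)\bmod p$. The form \eqref{Binary} is nondegenerate mod $p$, so it takes every nonzero value at a smooth point. Hensel's lemma gives $h\in\SL(2,\Z_p)$ with $D(\gamma hx)=ut^2$.
\end{proof}

Now fix $x$ and $b$ as in this lemma, an integer $j\ge1$, and a $j$th root $\vartheta$ of $\theta$. Let $P$ be a finite set containing $S$, the primes dividing $b\Delta$, and the primes for which $\OO_{E,p}\,y_1\ne\OO_p^2$. Let $E_0$ be the largest abelian extension of $E$ inside $E(\vartheta)$ whose Artin map is trivial on the ideles of $F$. Conjugation acts on its idele class quotient by inversion, so $E_0$ is Galois over $F$. By Hilbert's Theorem 90, each $\zeta\in E_P$ with $\zeta\bar\zeta=1$ equals $z/\bar z$, for some $z\in E_P^\times$ unique up to $F_P^\times$. Let $\varphi(\zeta)\in\mathrm{Gal}(E_0/E)$ be the Artin symbol of $z$.

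\begin{lemma}\label{Global}
Let $m^*\in\Z_P$ be such that $(m^*)^j-\theta$ is invertible in $E_P$. Let $y^*=\zeta^*((m^*)^j-\theta)y_1\in K_P^2$ be a solution with $\varphi(\zeta^*)=1$, and let $W$ be a neighborhood of $y^*$. Then there are a neighborhood $V^*$ of $m^*$, a set of primes $q\notin P$ with $\sum 1/q=\infty$, and residues $m_q\not\equiv0\bmod q$, with the following property. If an integer $m\in V^*$ satisfies $m\equiv m_q\bmod q$ for one of these primes, then there is a solution $y\in K^2\cap W$ for $m^j$ which is integral outside $P$.

If moreover $y^*\in\left(\prod_{p\in P}H_p\right)x$ and $W$ is small enough, then $y\in H(Q)x$.
\end{lemma}

By the Chinese remainder theorem, almost every integer in $V^*$ satisfies one of these congruences.

\begin{proof}
Write $\zeta^*=z^*/\bar z^*$. Choose $V^*$ and a compact open subgroup $B\subset E_P^\times$ such that $(z/\bar z)(m^j-\theta)y_1\in W$ for all $z\in z^*B$ and $m\in V^*$. Put $B'=E_\infty^\times\times B\times\prod_{p\notin P}\OO_{E,p}^\times$, and let $E'$ be the class field of $E$ attached to $E^\times\mathbb{A}_F^\times B'$. We have $E'\cap E(\vartheta)\subset E_0$. Since $\varphi(\zeta^*)=1$, the Artin symbol of $z^*$ on $E'$ extends to an element of $\mathrm{Gal}(E'(\vartheta)/E(\vartheta))$.

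By Chebotarev's theorem, a set of degree one primes of $E(\vartheta)$ of positive density have this Frobenius. Choose one above each rational prime $q\notin P$ which occurs. Let $\mathfrak q$ be the prime of $E$ below it, and let $m_q$ be the residue of $\vartheta$. Then $m_q\not\equiv 0$, and $\mathfrak q$ divides $m^j-\theta$ whenever $m\equiv m_q\bmod q$.

A uniformizer $\varpi$ at $\mathfrak q$ has the same Artin symbol on $E'$ as $z^*$. So $z^*\in\varpi\pi\mathbb{A}_F^\times B'$ for some $\pi\in E^\times$. The element $\zeta=\pi/\bar\pi$ has divisor $\bar{\mathfrak q}/\mathfrak q$ outside $P$, and at $P$ it equals $z/\bar z$ with $z\in z^*B$. Therefore $y=\zeta(m^j-\theta)y_1$ lies in $W$ and is integral outside $P$.

For the last statement, write $y=hx$ with $h\in\SL(2,\Q)$. By \eqref{Transitive}, $h\in H_p$ for $p\notin P$, and also for $p\in P$ if $W$ is small. Hence $h\in H(Q)$.
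\end{proof}

When $j=1$ we have $E_0=E$, and the condition on $\varphi$ is empty. We use this case to sharpen Proposition \ref{Existence}.

\begin{lemma}\label{PrimeSquare}
In Proposition \ref{Existence}, we can take $b$ to be an $S$-unit times an arbitrarily large prime.
\end{lemma}

\begin{proof}
We may assume that $x_0$ is generic and that $U$ lies in the given neighborhood. After multiplying $u$ by the square of an $S$-unit, we may also assume that $t_0\in\Z_S^\times$. Proposition \ref{Existence}, applied at $y_0$, gives a vector $x$ as in Lemma \ref{LocalSolutions} with $\psi_r(x)=1$. Choose $m^*\in\Z_P^\times$, with $S$-component in $V$, such that $m^*-\theta$ is invertible. Apply Lemmas \ref{LocalSolutions} and \ref{Global} with $j=1$. We obtain a reduced residue class, all of whose members $m$ satisfy $um^2\in D(\Lambda_Qx)$. It contains arbitrarily large primes by Dirichlet's theorem. The orbit $\Lambda_Qx$ lies in $\X\cap U$, and $\psi_r=1$ on it.
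\end{proof}

\begin{lemma}\label{Degree}
Suppose that $b$ is an $S$-unit times a prime $\ell\notin S$ with $\ell\nmid j\Delta$. Then $E_0/E$ is totally ramified above $\ell$, and $2[E_0:E]$ divides $\gcd(2j,e)$.
\end{lemma}

\begin{proof}
The polynomial $X^j-\theta$ is Eisenstein at the primes above $\ell$, so $E(\vartheta)/E$ is totally ramified there, of degree $j$. In particular, any $2j$th root of unity in $E(\vartheta)$ lies in $E$.

Let $i=[E_0:E]$, a divisor of $j$. The norm of $\vartheta$ to $E_0$ is a $j$th root of unity times $\eta=\vartheta^{j/i}$. So $\eta\in E_0$, and $E_0=E(\eta)=F(\eta)$. The minimal polynomial of $\eta$ over $F$ is therefore $X^{2i}-\theta^2$. It splits in $E_0$, because $E_0/F$ is Galois. So the $2i$th roots of unity lie in $E_0$, hence in $E$, hence in $\mu$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Local}]
Take a generic $x_0\in\X_r$ with $D(x_0)=um_0^k$, and make the constructions above with $t_0=m_0^j$. Let $V_0\subset\Z_S$ be a compact open neighborhood of $m_0$ whose $j$th powers lie in $V$. By Lemma \ref{PrimeSquare}, applied at $y_0$, there is $x\in\X\cap U_0$ with $\psi_r(x)=1$ and $D(x)=ub^2$, where $b$ is an $S$-unit times an arbitrarily large prime $\ell$. We may assume that $\ell\nmid j\Delta$ and $\OO_{E,\ell}\,y_1=\OO_\ell^2$.

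Consider any $m^*\in\Z_P$ whose $S$-component lies in $V_0$, whose $\ell$-component is a unit, and for which $(m^*)^j-\theta$ is invertible. Lemma \ref{LocalSolutions} gives a solution $y^*\in\left(\prod_{p\in P}H_p\right)x$ for $(m^*)^j$. Write it in the form \eqref{Line}, with multiplier $\zeta^*$. We claim that $\varphi(\zeta^*)=1$.

To prove this, we vary the $\ell$-component of $y^*$ over the set $Y$ of all solutions in $\OO_\ell^2$, keeping the other components fixed. Since $(m^*)^j-\theta$ is a unit at $\ell$, the group $T=\{\zeta\in\OO_{E,\ell}:\zeta\bar\zeta=1\}$ acts simply transitively on $Y$. Give $Y$ its invariant probability measure. Every element of $Y$ is congruent mod $\ell$ to some $z\xi$, with $z\in(\OO/\ell)^\times$ and $\xi\in\F_\ell^2$. Define two open and closed subsets of $Y$ by
\[
Y_0=\{\varphi=1\},\qquad Y_1=\left\{\res z\ell^{2e/r}=1\right\}.
\]
By Lemma \ref{Degree} and local class field theory, $\varphi$ maps $T$ onto $\mathrm{Gal}(E_0/E)$. So $Y_0$ has measure $1/[E_0:E]\ge2/r$.

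The set $Y_1$ has measure exactly $2/r$. Indeed, Lemma \ref{Identity} remains valid mod $\ell$, and $T$ maps onto the norm one group mod $\ell$. So $Y$ reduces uniformly onto the set of vectors $z\xi$ with $\N z\cdot D(\gamma\xi)\equiv u(m^*)^k$. The nondegenerate form \eqref{Binary} takes all nonzero values equally often. Hence $\res z\ell$ is uniformly distributed in $\mu$.

Finally, $Y_0\subset Y_1$. Given $y_\ell\in Y_0$, Lemma \ref{Global} produces a positive integer $m$ prime to $\ell$ and a rational solution $y$ for $m^j$ which lies in $U$, is integral outside $S$, and is congruent to $y_\ell$ mod $\ell$. At each prime outside $S$ either $D(y)$ or $D(\gamma y)$ is a unit, so $y$ is unimodular. It need not lie in $\X$, but Lemma \ref{Stable} still applies to it. Since $D(y)=ub^2$, $D(\gamma y)=um^k$ and $r\mid k$, we get
\[
\res z\ell^{2e/r}=\psi_r(y)=\psi_r(\gamma y)=1 .
\]

Comparing measures gives $Y_0=Y_1$. The $\ell$-component of our original $y^*$ lies in $\SL(2,\Z_\ell)x$, and $\psi_r(x)=1$, so this component lies in $Y_1$. This proves the claim.

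By Lemma \ref{Global}, we now have $um^k\in D(\X)$ for almost all integers $m$ in a neighborhood of $m^*$. The permitted $m^*$ make up a proportion $1-1/\ell$ of the preimage of $V_0$ in $\Z_P$. Finitely many of the neighborhoods cover all of them except a set of arbitrarily small measure. So the integers $m\in V_0$ with $um^k\notin D(\X)$ have upper density at most $1/\ell$. As $V_0$ does not depend on $\ell$, their density is zero.
\end{proof}

\section{Completeness of the Obstructions}

It remains to allow $u$ to have prime factors outside $S$.

\begin{lemma}\label{Enlarge}
Let $u$ be a positive integer, let $k$ be even, and let $r=\gcd(k,e)$. Let $r_0$ be the greatest common divisor of $r$ and the $v_p(u)$ for $p\notin S$. Let $S'$ consist of $S$ and the primes dividing $u$. Suppose that $m_0\in\Z_{S'}\cap\Q_{S'}^\times$, and that the $S$-component of $um_0^k$ lies in $cD(\X_{r_0})$. Then $um^k$ is a curvature for almost all positive integers $m$ in some neighborhood of $m_0$.
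\end{lemma}

\begin{proof}
Write $\psi'$ and $\X'_r$ for the objects defined with $S'$ in place of $S$, and put $\nu=um_0^k/c$. By Proposition \ref{Local} for $S'$, it suffices to show that $\nu\in D(\X'_r)$.

Choose a generic $x_0\in\X_{r_0}$ with $D(x_0)=\nu$ in $\Q_S$, a stable pair $(U,Q)$ at $x_0$, and $x\in\X\cap U$ with $\psi_{r_0}(x)=1$. Then $\psi(x)$ is an $r_0$th power in $\mu$. Since $r\mid k$, the greatest common divisor of $r$ and the $v_p(\nu)$ for $p\in S'\setminus S$ is $r_0$. So we can choose $z_p\in\OO_p^\times$, from a fixed finite set, such that
\begin{equation}\label{Adjust}
\psi(x)\prod_{p\in S'\setminus S}\res{z_p}{p}^{-v_p(\nu)}
\end{equation}
is an $r$th power in $\mu$. The vector $x_p=(\delta\nu/(2\bar z_p),\,z_p)\in\OO_p^2$ has $D(x_p)=\nu$. By Lemma \ref{Strong}, some $\lambda x$ with $\lambda\in\Lambda_Q$ is as close as we like to $x_p$ for all $p\in S'\setminus S$. Since $\psi(\lambda x)=\psi(x)$, the value $\psi'(\lambda x)$ is \eqref{Adjust}, and so $\psi'_r(\lambda x)=1$. Shrinking $U$ and passing to a subsequence, these vectors converge to a point of $\X_r'$ at which $D=\nu$.
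\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
We begin with (2), using the notation of Lemma \ref{Enlarge}. Let $\Omega\subset\Z_{S'}$ be the set of $m_0$ such that the $S$-component of $um_0^k$ lies in $cD(\X_{r_0})$ for one of the finitely many orbits. This set is compact. Since $r_0$ divides $r(um^k)$, it contains every $m$ for which $um^k$ is unobstructed. Remove from $\Omega$ the points divisible by $p^A$ for some $p\in S'$. What remains is covered by finitely many of the neighborhoods from Lemma \ref{Enlarge}. So the exceptional $m$ have upper density at most $\sum_{p\in S'}p^{-A}$, which tends to zero as $A\to\infty$.

For (1), recall that every positive curvature is unobstructed. Conversely, suppose that $n=um_1^k$ is unobstructed. Apply Lemma \ref{Enlarge} with $n$ and $2k$ in place of $u$ and $k$, and with $m_0=1$. It shows that $nm^{2k}=u(m_1m^2)^k$ is a curvature for infinitely many $m$.
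\end{proof}

\begin{proof}[Proof of Corollary \ref{Squares}]
Since $H(L)$ has finitely many cusps, only finitely many values $s'$ of $s$ arise from the different choices of a circle tangent to $\C_0$, each moved into position by an element of $\SL(2,\Z)$. Enlarge $S$ so that they are all $S$-units.

Let $n$ be an admissible square, and let $\C$ be a circle whose curvature $a$ is very close to $n$ in $\Z_S$. Then $a>0$, since a packing has at most one negative curvature. Also $a$ is a square times an integer $a'$ which is a square in $\Z_S^\times$. For such curvatures, the definitions in \cite{HKRS, SSWWZ} read $\chi_2(\A)=\res{\pm\rho}{a}$. Here the symbol is the Kronecker symbol, and $\rho$ is the sum of $a$ and a coprime tangent curvature.

By \eqref{Tangent}, $\rho=cs'\N\beta$, where $\beta$ is the second coordinate of a vector in the $\SL(2,\Z)$-orbit of the vector of $\C$. Quadratic reciprocity gives $\res{\pm cs'}{a'}=1$. Therefore
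\[
\chi_2(\A)=\res{\N\beta}{a'}=\psi_2(\C).
\]
So if $\chi_2(\A)=1$, every admissible square $n$ with $r(n)=2$ is unobstructed. We have $r(m^2)=2$ for almost all $m$. In the octahedral and cubic cases $K=\Q(\sqrt{-2})$, so $e=2$ and $r(m^k)=2$ for all $m$ and all even $k$. The corollary now follows from Theorem \ref{Main}(2).
\end{proof}

\end{document}
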